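\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\one}{\mathbf 1}
\newcommand{\uu}{\mathbf u}

\title{The limit shape of slightly supercritical\\ high-dimensional Bernoulli percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the chemical distance for Bernoulli percolation on $\Z^d$ in high dimensions, including the nearest-neighbour model with $d\ge 11$. We prove that the rescaled limit shape converges to a Euclidean ball as $p\downarrow p_c$, and we give an asymptotically exact formula for its radius. This proves, in high dimensions, a conjecture stated by Gu, Hutchcroft, and Li (2026), and sharpens their up-to-constant estimate on the time constant.
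\end{abstract}

\section{Introduction}

Fix integers $d\ge2$ and $L\ge 1$. Two distinct points $x,y\in\Z^d$ are joined by an edge, and we write $x\sim y$, if $\|x-y\|_1\le L$. This is the \emph{nearest-neighbour} model when $L=1$, and the \emph{spread-out} model otherwise. Under $\PP_p$, edges are open independently with probability $p$. We write $p_c$ for the critical point and $\tau_p(x):=\PP_p[0\leftrightarrow x]$ for the two-point function.

The \emph{chemical distance} $D(x,y)$ is the length of a shortest open path from $x$ to $y$, and is infinite if there is no such path. For $p>p_c$, it obeys a shape theorem \cite{AP96,GM04}: there is a norm $\mu_p$ on $\R^d$ such that, almost surely on $\{0\leftrightarrow\infty\}$,
\begin{equation}\label{eq:shape}
\tfrac1n\{x\in\Z^d: D(0,x)\le n\}\longrightarrow\{x\in\R^d:\mu_p(x)\le 1\}
\end{equation}
in the Hausdorff distance. The set on the right is the \emph{limit shape}, and $\mu_p(\mathbf e_1)$ is the \emph{time constant}, where $\mathbf e_1=(1,0,\dots,0)$. These references treat $L=1$; see Remark~\ref{rem:main} for $L\ge2$.

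This paper concerns the behaviour of $\mu_p$ as $p\downarrow p_c$ when $d>6$. Let $|\cdot|$ and $\|\cdot\|$ be the $\ell^\infty$ and Euclidean norms, and let $\langle x\rangle:=\max(1,|x|)$. The basic estimate in these dimensions is
\begin{equation}\tag{$*$}\label{eq:star}
\tau(x):=\tau_{p_c}(x)\asymp \langle x\rangle^{2-d}.
\end{equation}
It is known for the nearest-neighbour model with $d\ge11$ \cite{Har08,FvdH17}, and for $d>6$ when $L$ is large \cite{HHS03}. The order of the time constant was found only recently.

\begin{Prop}[{\cite[Theorem~1.3]{GHL26}}]\label{prop:GHL}
Let $L=1$ and $d\ge9$, and assume that $\tau(x)\sim A\|x\|^{2-d}$ for some $A>0$. Then $\mu_p(\mathbf e_1)\asymp(p-p_c)^{-1/2}$ for $p\in(p_c,1]$.
\end{Prop}

An estimate up to constants cannot distinguish one norm from another. It is conjectured that the lattice is forgotten at the critical point, in the sense that $\mu_p/\mu_p(\mathbf e_1)$ converges to the Euclidean norm; see \cite[Section~1.2]{GHL26}. Statements of this kind are known on the triangular lattice, through conformal invariance, for the Wulff crystal \cite{DC13} and for Bernoulli first-passage percolation \cite{Yao21}. In high dimensions, there are precise results on the subcritical two-point function \cite{LS26} and on distances inside critical clusters \cite{CCHS25b,BH26}. These do not determine $\mu_p$, whose definition takes $n\to\infty$ at a fixed $p>p_c$.

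We prove the conjecture in high dimensions. Besides \eqref{eq:star}, we use the construction of the incipient infinite cluster by Chatterjee, Chinmay, Hanson, and Sosoe. Let $\Lambda_n:=\{x\in\Z^d:|x|\le n\}$.

\begin{Prop}[\cite{CCHS25a}]\label{prop:IIC}
Consider the nearest-neighbour model with $d\ge11$, or a sufficiently spread-out model with $d>6$. There is a probability measure $\mathbb Q$ such that, for every event $E$ depending on finitely many edges,
\begin{equation}\tag{$**$}\label{eq:IIC}
\lim_{n\to\infty}\ \sup_{V,A}\ \big|\PP_{p_c}[E\mid 0\leftrightarrow V\text{ in }\Z^d\setminus A]-\mathbb Q[E]\big|=0.
\end{equation}
The supremum is over all $V,A\subset\Z^d\setminus\Lambda_n$ for which the conditioning has positive probability.
\end{Prop}

Our formula for $\mu_{p_c+\eps}$ involves three characteristics of the \emph{subcritical} cluster at $p_c-\eps$:
\begin{equation}\label{eq:scales}
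\begin{gathered}
\chi_\eps:=\sum_x\tau_{p_c-\eps}(x),\qquad
\xi_\eps^2:=\frac1{2d\,\chi_\eps}\sum_x\|x\|^2\tau_{p_c-\eps}(x),\\
\ell_\eps:=\frac1{\chi_\eps}\sum_x\EE_{p_c-\eps}\big[D(0,x)\one\{0\leftrightarrow x\}\big].
\end{gathered}
\end{equation}
They are the susceptibility, the correlation length of order two, and the mean chemical distance to a point of the cluster.

\begin{Thm}\label{thm:main}
Let $d>6$ and assume that \eqref{eq:star} and \eqref{eq:IIC} hold. Then, uniformly in $x\in\R^d\setminus\{0\}$,
\begin{equation}
\mu_{p_c+\eps}(x)=(1+o(1))\,\frac{\ell_\eps}{2\,\xi_\eps}\,\|x\|\qquad\text{as }\eps\downarrow0.
\end{equation}
In particular, this holds for the nearest-neighbour model in every dimension $d\ge 11$.
\end{Thm}

\begin{Rem}\label{rem:main}
$(i)$ The factor $2$ is the speed of the front of $\partial_tf=\Delta f+f$, as for a branching random walk \cite{Big78}. It depends neither on $d$ nor on $L$.

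$(ii)$ We do not prove that $\sqrt\eps\,\mu_{p_c+\eps}(\mathbf e_1)$ converges. Theorem~\ref{thm:main} reduces this to the same question for the subcritical quantity $\sqrt\eps\,\ell_\eps/\xi_\eps$.

$(iii)$ For $L\ge 2$, we take \eqref{eq:shape} as the definition of $\mu_p$ and assume that the limit exists. This is used only in the last step of Section~\ref{sec:main}. The matching bounds on the speed, \eqref{eq:upper} and \eqref{eq:lower}, are proved for all $L$ without it.
\end{Rem}

The conjecture follows, together with the estimate of Proposition~\ref{prop:GHL} near $p_c$ without the restriction $d\ge9$.

\begin{Coro}\label{cor:main}
Let $d>6$ and assume that \eqref{eq:star} and \eqref{eq:IIC} hold. As $p\downarrow p_c$, the norm $\mu_p/\mu_p(\mathbf e_1)$ converges to the Euclidean norm, and $\mu_p(\mathbf e_1)\asymp(p-p_c)^{-1/2}$.
\end{Coro}
\begin{proof}
The first claim is immediate from Theorem~\ref{thm:main}. For the second, Lemma~\ref{lem:scales} below gives $\ell_\eps/\xi_\eps\asymp\eps^{-1/2}$.
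\end{proof}

The proof rests on an idea of Panis and Schapira \cite{PS25}, who reversed the BK inequality up to a constant in order to estimate the half-space two-point function. Building on \cite{KN11,ASS25}, they use that an explored cluster is so thin that its regular points have a capacity comparable to their number. A second moment argument then restarts a connection from these points at a constant cost. We apply this mechanism repeatedly in time, after blocks of $K\ell_\eps$ steps. The cost of a restart does not depend on $K$, whereas a block gains a factor exponential in $K$. As a result, the true speed agrees with the one predicted by first moments. We use the Newtonian capacity in place of the $(d-4)$-capacity, and an energy bound in place of regular points.

Two other ingredients come from earlier work. The block construction with sprinkling is in the tradition of \cite{BDS89,GM90}, and a renormalisation at the correlation length is also the main tool of \cite{GHL26}. To compute first moments, we turn the differential inequalities of \cite{AN84} into an asymptotic identity. Related factorisations at $p_c$, based on the incipient infinite cluster, appear in \cite{CCHS25b,BH26}.

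\paragraph{Notations.} The symbols $\lesssim$, $\gtrsim$, $\asymp$ hide constants depending only on $d$ and $L$. We set $\Lambda_r(x):=x+\Lambda_r$ and $\chi(p):=\sum_x\tau_p(x)$. Paths are self-avoiding, and $|\gamma|$ is the number of edges of a path $\gamma$. For $S\subset\Z^d$, $D_S(x,y)$ is the length of a shortest open path from $x$ to $y$ with all its vertices in $S$. We use the convention $e^{-s\cdot\infty}=0$.

\paragraph{Known estimates.} Under \eqref{eq:star}, one has $\tau*\tau(x)\lesssim\langle x\rangle^{4-d}$ and $\tau*\tau*\tau(x)\lesssim\langle x\rangle^{6-d}$. Critical clusters are therefore finite \cite{BA91}. Moreover, for $q<p_c$,
\begin{equation}\label{eq:sub}
\chi(q)\asymp(p_c-q)^{-1},\qquad \tau_q(x)\lesssim\langle x\rangle^{2-d}e^{-c\sqrt{p_c-q}\,|x|},
\end{equation}
by \cite{AN84} and \cite[Theorem~1.1]{HMS23}. Finally, by \cite[Theorem~1.7]{PS26}, for $q<p_c$ close to $p_c$,
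\begin{equation}\label{eq:phi}
\varphi_q(\Lambda_r):=q\sum_{u\in\Lambda_r,\ v\notin\Lambda_r,\ u\sim v}\PP_q[0\leftrightarrow u\text{ in }\Lambda_r]\lesssim e^{-c\sqrt{p_c-q}\,r}.
\end{equation}

\paragraph{A weighted van den Berg--Kesten inequality.} We refer to \cite{Gri99} for the BK and FKG inequalities and for Russo's formula. Let $\tau^r_q(x)$ be the $\PP_q$-probability that $0$ and $x$ are joined by an open path of length at least $r$, and let $\tau^r:=\tau^r_{p_c}$. Given finitely many triples $(x_i,y_i,r_i)$, let $\Theta$ be the least total length of a family of edge-disjoint open paths $\gamma_i$ from $x_i$ to $y_i$ with $|\gamma_i|\ge r_i$. Then, for $s\ge0$ and $q=pe^{-s}$,
\begin{equation}\tag{BK}\label{eq:BK}
\EE_p[e^{-s\Theta}]\le\prod_i\tau_q^{r_i}(y_i-x_i).
\end{equation}
Indeed, keep each open edge independently with probability $e^{-s}$. The result has law $\PP_q$, and an optimal family survives with probability $e^{-s\Theta}$. The usual BK inequality then gives the claim. In particular, for $q\le p$,
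\begin{equation}\label{eq:thin}
\PP_p[D(0,x)\le t]\le(p/q)^t\,\tau_q(x).
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From now on, $d>6$ and \eqref{eq:star} and \eqref{eq:IIC} hold. We drop the index $\eps$ in \eqref{eq:scales}. We begin by recording the orders of these three quantities.

\begin{Lem}\label{lem:scales}
For each integer $j\ge0$ there is $C_j$ such that, for $q=p_c-\eps$ with $\eps$ small,
\begin{equation}\label{eq:moments}
\sum_x\|x\|^j\tau_q(x)\le C_j\,\eps^{-1-j/2},\qquad\sum_x\EE_q\big[D(0,x)^j\one\{0\leftrightarrow x\}\big]\le C_j\,\eps^{-1-j}.
\end{equation}
Moreover, $\chi\asymp\ell\asymp\xi^2\asymp\eps^{-1}$.
\end{Lem}
\begin{proof}
The first bound follows from \eqref{eq:sub}. Cutting a geodesic at $j$ of its vertices and using \eqref{eq:BK} bounds the second sum by $j!\,\chi^{j+1}$. It remains to bound $\xi$ and $\ell$ from below. By \eqref{eq:star}, $\sum_{|x|\le r}\tau_q(x)\lesssim r^2$. By \eqref{eq:thin}, $\sum_x\PP_q[D(0,x)\le t]\le e\,\chi(p_ce^{-1/t})\lesssim t$. Both sums are at most $\chi/2$ when $r^2=t=c/\eps$ with $c$ small.
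\end{proof}

The theorem follows from two propositions, proved in Sections~\ref{sec:first} and~\ref{sec:speed}. The first identifies the expected number of points at a given position and chemical distance. Let $h_t(x):=(4\pi t)^{-d/2}e^{-\|x\|^2/4t}$.

\begin{Prop}\label{prop:first}
Let $b\in\R$, $\lambda\in\R^d$ and $0\le t_1<t_2<\infty$. Let $U$ be a cube in $\R^d$, or $U=\R^d$. As $\eps\downarrow0$,
\begin{equation}
\frac1\chi\sum_{x\in\Z^d\cap\,\xi U}e^{\lambda\cdot x/\xi}\,\PP_{p_c+b\eps}\big[t_1\ell\le D(0,x)\le t_2\ell\big]\longrightarrow\int_{t_1}^{t_2}\!\!\int_Ue^{\lambda\cdot x}\,e^{bt}h_t(x)\,dx\,dt.
\end{equation}
\end{Prop}

For $b=1$, the density $e^{t}h_t(x)$ is exponentially large when $\|x\|=\mathsf vt$ with $\mathsf v<2$. The second proposition says that all these speeds are achieved. For a unit vector $\uu$, let
\begin{equation}
H_n(\uu):=\max\{\uu\cdot x: D(0,x)\le n\}.
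\end{equation}

\begin{Prop}\label{prop:speed}
Let $\uu$ be a unit vector and let $\mathsf v<2$. For every small enough $\eps>0$, with positive $\PP_{p_c+\eps}$-probability,
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\frac{H_n(\uu)}n\ge\mathsf v\,\frac\xi\ell.
\end{equation}
\end{Prop}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Let $p=p_c+\eps$ and fix a unit vector $\uu$. We first prove an upper bound matching \eqref{eq:lower}. Set
\begin{equation}
a_t:=\sum_xe^{\uu\cdot x/\xi}\,\PP_p[D(0,x)=t],\qquad A_t:=a_0+\dots+a_t.
\end{equation}
The set $\{u:D(0,u)=t\}$ can be found by revealing the edges that touch a vertex at distance less than $t$ from $0$. A geodesic from $0$ uses none of these edges after time $t$. Hence
\begin{equation}
\PP_p[t<D(0,x)\le t+t']\le\sum_u\PP_p[D(0,u)=t]\,\PP_p[D(u,x)\le t'],
\end{equation}
so that $A_{t+t'}\le A_t+a_tA_{t'}$.

Fix $K\ge1$. Proposition~\ref{prop:first}, with $b=1$, $\lambda=\uu$ and $U=\R^d$, gives $\sum_{K\ell\le t\le(K+1)\ell}a_t\le\chi e^{2K+2}$ for small $\eps$. Since $\chi\asymp\ell$, there is an integer $t\ge K\ell$ with $a_t\le e^{2K+C}$, where $C>0$ does not depend on $K$. By induction, $A_{jt}\le jA_te^{(2K+C)j}$. Markov's inequality then gives
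\begin{equation}
\PP_p[H_{jt}(\uu)\ge(2K+C+1)j\xi]\le jA_te^{-j}.
\end{equation}
By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\frac{H_n(\uu)}n\le\Big(2+\frac{C+1}K\Big)\frac\xi\ell.
\end{equation}

By \eqref{eq:shape}, on $\{0\leftrightarrow\infty\}$ the ratio $H_n(\uu)/n$ converges to $\mu_p^*(\uu):=\max\{\uu\cdot x:\mu_p(x)\le1\}$. Since $K$ and $\mathsf v$ are arbitrary, \eqref{eq:lower} and \eqref{eq:upper} show that the norms $\frac\ell{2\xi}\mu_p^*$ converge pointwise to $\|\cdot\|$. Pointwise convergence of norms is uniform on the unit sphere. Passing to the dual norms completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:first}}\label{sec:first}

We work with Laplace transforms in time. In Sections~\ref{sec:endpoint} and~\ref{sec:riccati}, we fix $\sigma>0$, let $b$ vary in a compact subinterval of $(-\infty,p_c\sigma/2)$, and set
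\begin{equation}
p=p_c+b\eps,\qquad s=\sigma\eps,\qquad q=pe^{-s/2},\qquad G(x):=\EE_p[e^{-sD(0,x)}].
\end{equation}
For small $\eps$ one has $q\le p_c-c\eps$. Thus $G\le\tau_q\le\tau$ and $\chi(q)=O(\eps^{-1})$. We will apply \eqref{eq:BK} with $s/2$ in place of $s$. All error terms are uniform in $b$ and refer to the limit $\eps\downarrow0$.

As critical clusters are finite, $\tau^r$ decreases to $0$ pointwise. By dominated convergence, as $r\to\infty$,
\begin{equation}\label{eq:tail}
\tau^r*\tau(z)\to0\ \text{ for every }z,\qquad\nabla(r):=\max_{v\sim0}\ \tau^r*\tau*\tau(v)\to0.
\end{equation}

\subsection{The configuration near an endpoint}\label{sec:endpoint}

The configuration near the endpoint of a long geodesic is nearly independent of its length.

\begin{Lem}\label{lem:mix}
For every event $E$ depending on finitely many edges,
\begin{equation}
\sum_x\big|\EE_p[\one_E\,e^{-sD(0,x)}]-\mathbb Q[E]\,G(x)\big|=o(\eps^{-1}).
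\end{equation}
\end{Lem}
\begin{proof}
Let $\delta>0$. Choose $n$ such that $E$ depends only on edges inside $\Lambda_n$, and such that the difference in \eqref{eq:IIC} is at most $\delta$ for all $V,A$ outside $\Lambda_{n-L}$. Let $m>n$. The points $x\in\Lambda_n$ contribute $O(1)$, so let $x\notin\Lambda_n$. Set $t:=\min_{z\in\Lambda_n}D(x,z)$. When $t<\infty$, define
\begin{equation}
\mathcal A:=\{z:D(x,z)<t\},\qquad\mathcal V:=\{z:D(x,z)=t\},\qquad\mathcal J:=\{0\leftrightarrow\mathcal V\text{ in }\Lambda_m\setminus\mathcal A\}.
\end{equation}
The set $\mathcal A$ avoids $\Lambda_n$, and $\mathcal V$ avoids $\Lambda_{n-L}$. The triple $(t,\mathcal A,\mathcal V)$ is determined by the edges touching $\mathcal A$, and given this triple, $E$ and $\mathcal J$ depend only on the other edges. The pair $(\mathcal V\cap\Lambda_m,\mathcal A\cap\Lambda_m)$ takes finitely many values. By \eqref{eq:IIC} and continuity in $p$, for small $\eps$ and all $x\notin\Lambda_n$,
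\begin{equation}\label{eq:mix1}
\big|\EE_p[\one_E\one_{\mathcal J}e^{-st}]-\mathbb Q[E]\,\EE_p[\one_{\mathcal J}e^{-st}]\big|\le2\delta\,\EE_p[\one_{\mathcal J}e^{-st}].
\end{equation}

We now compare $\one_{\mathcal J}e^{-st}$ with $e^{-sD(0,x)}$. On $\mathcal J$, one has $t\le D(0,x)\le t+|\Lambda_m|$, so their ratio is $1+O(\eps)$.

Suppose that $D(0,x)<\infty$ and that $\mathcal J$ fails. Let $\gamma$ be a geodesic from $x$ to $0$. It is in $\mathcal V$ at time $t$ and avoids $\mathcal A$ afterwards. Its part from time $t$ onwards is therefore not contained in $\Lambda_m$, and has length at least $m/L$. Let $\pi$ be a geodesic of length $t$ from $x$ to some $z\in\Lambda_n$, and let $w$ be the last vertex of $\pi$ on $\gamma$. Then $\gamma$ visits $w$ by time $t$. We obtain edge-disjoint paths from $x$ to $w$, from $w$ to $0$, and from $w$ to $z$. Their total length is at most $2D(0,x)$, and the second has length at least $m/L$. By \eqref{eq:BK},
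\begin{equation}
\sum_{x\notin\Lambda_n}\EE_p[e^{-sD(0,x)}\one_{\mathcal J^c}]\le\chi(q)\sum_{z\in\Lambda_n}\tau^{m/L}*\tau(z).
\end{equation}
Combine this with \eqref{eq:mix1} and \eqref{eq:tail}. Then let $\eps\to0$, $m\to\infty$ and $\delta\to0$, in this order.
\end{proof}

\subsection{Factorisation of the derivative}\label{sec:riccati}

Fix $v\sim0$. Let $\omega'$ be the configuration with the edge $\{0,v\}$ closed, and let $D'$ be its chemical distance. Define
\begin{equation}
\Delta_v(y,x):=\Big(e^{-s(D'(y,0)+1+D'(v,x))}-e^{-sD'(y,x)}\Big)_+.
\end{equation}
Opening $\{0,v\}$ increases $e^{-sD(y,x)}$ by $\Delta_v(y,x)+\Delta_v(x,y)$, since at most one of these two terms is positive.

Let $\Xi(y,x)$ be the maximum of $e^{-s(|\gamma_1|+|\gamma_2|)}$ over vertex-disjoint $\omega'$-open paths $\gamma_1$ from $0$ to $y$ and $\gamma_2$ from $v$ to $x$. It is zero if there are none. When $\Delta_v(y,x)>0$, the $D'$-geodesics from $0$ to $y$ and from $v$ to $x$ are vertex-disjoint. Hence, by \eqref{eq:BK},
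\begin{equation}\label{eq:Xi}
\Delta_v(y,x)\le\Xi(y,x),\qquad\EE_p[\Xi(y,x)]\le\tau_q(y)\,\tau_q(x-v).
\end{equation}
Russo's formula and translation invariance give, in integrated form,
\begin{equation}\label{eq:russo}
\partial_pG(z)=\sum_{v\sim0}\ \sum_{x-y=z}\EE_p[\Delta_v(y,x)].
\end{equation}
To justify this, apply Russo's formula to $e^{-sD}\one\{D\le n\}$, which depends on finitely many edges. Its increments are bounded by $\Xi(y,x)+\Xi(x,y)$, so we may let $n\to\infty$.

\begin{Lem}\label{lem:factor}
There is $\beta_v\in[0,1]$, independent of $b$ and $\sigma$, such that
\begin{equation}
\sum_{y,x}\big|\EE_p[\Delta_v(y,x)]-\beta_v\,G(y)\,G(x-v)\big|=o(\eps^{-2}).
\end{equation}
\end{Lem}
\begin{proof}
Let $t:=D'(0,y)$ and $\mathcal B_j:=\{z:D'(0,z)\le j\}$. Define
\begin{equation}
W(y,x):=\exp\big(-st-sD_{\Z^d\setminus\mathcal B_t}(v,x)\big),
\end{equation}
with $W=0$ if $t=\infty$. Note that $W\le\Xi$. Fix an integer $r\ge1$. We omit the arguments $(y,x)$.

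\emph{Step 1: replacing $\Delta_v$ by $W$.} Given $\gamma_1,\gamma_2$ as in the definition of $\Xi$, a \emph{rung} is an $\omega'$-open path $\pi$ from a vertex $w\in\gamma_1$ to a vertex $z\in\gamma_2$ which otherwise avoids both paths. It yields a path from $0$ to $v$ through $w$ and $z$. Let $\Xi_r$ be the maximum of $e^{-s(|\gamma_1|+|\gamma_2|+|\pi|)/2}$ over all triples for which this path has length at least $3r$. A triple splits at $w$ and $z$ into five edge-disjoint paths, so \eqref{eq:BK} gives
\begin{equation}\label{eq:rung}
\sum_{y,x}\EE_p[\Xi_r]\le3\nabla(r)\chi(q)^2.
\end{equation}

Suppose first that $D'(0,v)<3r$. Then $\Delta_v\le3rs\,\Xi$, by the triangle inequality. Also $W=0$ unless $t<3r$, which forces $|y|\le3rL$. By \eqref{eq:Xi}, this case contributes $O(\eps^{-1})$ to $\sum_{y,x}\EE_p|\Delta_v-W|$.

Suppose now that $D'(0,v)\ge3r$. Then every rung is allowed in the definition of $\Xi_r$.

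If $\Delta_v>0$, take geodesics $\gamma_1,\gamma_2$. If $\gamma_2$ avoids $\mathcal B_t$, then $\Delta_v\le W$. Otherwise, an $\omega'$-open path of length at most $t=|\gamma_1|$ joins $0$ to $\gamma_2$. It contains a rung, so $\Delta_v\le\Xi_r$. In both cases $\Delta_v-W\le\Xi_r$.

If $W>0$, let $\gamma_1$ be a geodesic, and let $\gamma_2$ be a shortest open path from $v$ to $x$ avoiding $\mathcal B_t$. The definition of $\Delta_v$ gives
\begin{equation}
W-\Delta_v\le sW+\min\big(W,e^{-sD'(y,x)}\big).
\end{equation}
If $D'(y,x)<\infty$, a geodesic from $y$ to $x$ contains a rung. The minimum is then at most $(We^{-sD'(y,x)})^{1/2}\le\Xi_r$.

Altogether, by \eqref{eq:Xi} and \eqref{eq:rung},
\begin{equation}\label{eq:step1}
\sum_{y,x}\EE_p|\Delta_v-W|\le3\nabla(r)\chi(q)^2+O(\eps^{-1}).
\end{equation}

\emph{Step 2: replacing $\mathcal B_t$ by $\mathcal B_{2r}$.} For a finite set $B$, let $G^B(x):=\EE_p[\exp(-sD_{\Z^d\setminus B}(v,x))]$. The pair $(t,\mathcal B_t)$ is determined by the edges touching $\mathcal B_t$. Hence $\EE_p[W]=\EE_p[e^{-st}G^{\mathcal B_t}(x)]$.

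If $|y|>2rL$, then $t>2r$. A path which avoids $\mathcal B_{2r}$ but not $\mathcal B_t$ can be cut at a vertex of $\mathcal B_t\setminus\mathcal B_{2r}$. So, by \eqref{eq:BK},
\begin{equation}
0\le G^{\mathcal B_{2r}}(x)-G^{\mathcal B_t}(x)\le\sum_{z\in\mathcal B_t\setminus\mathcal B_{2r}}\tau_q(z-v)\,\tau_q(x-z).
\end{equation}
For such a $z$, let $w$ be the last vertex of a geodesic from $0$ to $z$ that lies on a fixed geodesic from $0$ to $y$. We get edge-disjoint paths from $0$ to $w$, from $w$ to $z$, and from $w$ to $y$, of total length at most $2t$. One of the first two has length at least $r$. We apply \eqref{eq:BK} again. The points $|y|\le2rL$ contribute $O(\eps^{-1})$, so
\begin{equation}\label{eq:step2}
\sum_{y,x}\big|\EE_p[W]-\EE_p[e^{-st}G^{\mathcal B_{2r}}(x)]\big|\le2\nabla(r)\chi(q)^2+O(\eps^{-1}).
\end{equation}

\emph{Step 3: the two ends.} The set $\mathcal B_{2r}$ takes finitely many values $B$, and $G^B=0$ if $v\in B$. Let $E_B$ be the event that $\{0,v\}$ is closed and $\mathcal B_{2r}=B$. Let $E'_B$ be the event that all $n_B$ edges touching $B$ are closed. Then
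\begin{equation}
\EE_p[e^{-st}G^{\mathcal B_{2r}}(x)]=\sum_{B\not\ni v}\frac{\EE_p[\one_{E_B}e^{-sD(0,y)}]}{1-p}\cdot\frac{\EE_p[\one_{E'_B}e^{-sD(v,x)}]}{(1-p)^{n_B}}.
\end{equation}
Let $\mathbb Q_v$ be the translate of $\mathbb Q$ by $v$. By Lemma~\ref{lem:mix}, the right-hand side equals $\beta_{v,r}G(y)G(x-v)$ up to an error whose $\ell^1$ norm in $(y,x)$ is $o(\eps^{-2})$, where
\begin{equation}
\beta_{v,r}:=\sum_{B\not\ni v}\frac{\mathbb Q[E_B]}{1-p_c}\cdot\frac{\mathbb Q_v[E'_B]}{(1-p_c)^{n_B}}.
\end{equation}
By the FKG inequality, $\mathbb Q_v[E'_B]\le(1-p_c)^{n_B}$ and $\sum_B\mathbb Q[E_B]\le1-p_c$. Thus $\beta_{v,r}\in[0,1]$. Let $\beta_v$ be a limit point of $\beta_{v,r}$ as $r\to\infty$. The lemma follows from \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:tail}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:first}}]
Define a measure on $\R^d\times[0,\infty)$ and its Fourier--Laplace transform by
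\begin{equation}
\mathsf m_{\eps,b}:=\eps\sum_{x\in\Z^d}\sum_{t\ge0}\PP_{p_c+b\eps}[D(0,x)=t]\,\delta_{(\sqrt\eps x,\,\eps t)},\qquad F_\eps(b,\sigma,k):=\int e^{ik\cdot x-\sigma t}\,d\mathsf m_{\eps,b}.
\end{equation}
By symmetry, $F_\eps$ is real. Let $\beta:=\sum_{v\sim0}\beta_v$. By \eqref{eq:russo} and Lemma~\ref{lem:factor}, for fixed $\sigma>0$ and $k\in\R^d$,
\begin{equation}\label{eq:ode}
\partial_bF_\eps=\beta F_\eps^2+o(1),\qquad F_\eps=O(1),
\end{equation}
locally uniformly in $b<p_c\sigma/2$. By \eqref{eq:moments}, for $B>0$, $j\ge 0$ and $\eps$ small,
\begin{equation}\label{eq:momB}
\int\big(\|x\|^{2j}+t^j\big)\,d\mathsf m_{\eps,-B}\le C'_j\,B^{-1-j}.
\end{equation}

It suffices to show that every sequence $\eps\to0$ has a subsequence along which the proposition holds. By \eqref{eq:momB}, we may assume that for each integer $B\ge1$ the measures $\mathsf m_{\eps,-B}$ converge weakly, together with their moments. By \eqref{eq:ode} and Gr\"onwall's lemma, $F_\eps$ then converges for $b<p_c\sigma/2$ to a function $F$ satisfying
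\begin{equation}\label{eq:ode2}
\partial_bF=\beta F^2.
\end{equation}
For $b<0$, the convergence and \eqref{eq:ode2} extend to $\sigma=0$, because \eqref{eq:momB} makes $F_\eps$ Lipschitz in $\sigma$, uniformly in $\eps$.

If $F(\cdot,\sigma,k)$ is non-zero at one point, then \eqref{eq:ode2} shows that it never vanishes and that $1/F+\beta b$ does not depend on $b$. By \eqref{eq:sub}, $F(-B,0,0)\asymp1/B$ for all $B>0$. This forces $\beta>0$ and $F(-B,0,0)=1/(\beta B)$.

We identify $F$ by sending $B$ to infinity. Fix $(\sigma,k)$, and use the bound
\begin{equation}
\big|e^{-\sigma t}\cos(k\cdot x)-1+\sigma t+\tfrac12(k\cdot x)^2\big|\le C_{\sigma,k}(t^2+\|x\|^4).
\end{equation}
With \eqref{eq:momB} and the symmetries of $\Z^d$, it gives
\begin{equation}
F(-B,\sigma,k)=\frac1{\beta B}-\sigma T_B-\|k\|^2X_B+O(B^{-3}).
\end{equation}
Here $T_B$ and $X_B$ are the limits of $\int t\,d\mathsf m_{\eps,-B}$ and $\frac1{2d}\int\|x\|^2d\mathsf m_{\eps,-B}$. Both are $O(B^{-2})$. So $F(-B,\sigma,k)>0$ for large $B$, and
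\begin{equation}
\frac1{F(-B,\sigma,k)}-\beta B=(\beta B)^2\big(\sigma T_B+\|k\|^2X_B\big)+O(B^{-1}).
\end{equation}
The left-hand side does not depend on $B$. Let $B\to\infty$ along a sequence for which $(\beta B)^2(T_B,X_B)$ has a limit $(\alpha,\alpha')$. We obtain, for all $b<p_c\sigma/2$,
\begin{equation}\label{eq:F}
F(b,\sigma,k)=\frac1{\alpha\sigma+\alpha'\|k\|^2-\beta b}.
\end{equation}
Reading off the moments at $b=-1$ gives
\begin{equation}\label{eq:units}
\eps\chi\to1/\beta,\qquad\eps\ell\to\alpha/\beta,\qquad\eps\xi^2\to\alpha'/\beta.
\end{equation}
In particular, $\alpha,\alpha'>0$ by Lemma~\ref{lem:scales}.

Now fix $b\in\R$ and a large $\sigma_0$. The measures $e^{-\sigma_0t}\mathsf m_{\eps,b}$ are tight. In space, this follows from $G\le\tau_q$ and \eqref{eq:sub}. In time, it follows from the boundedness of $F_\eps(b,\sigma_0/2,0)$. For large $\sigma$, \eqref{eq:F} is the transform of
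\begin{equation}
\mathsf m_b:=\alpha^{-1}e^{\beta bt/\alpha}\,h_{\alpha't/\alpha}(x)\,dx\,dt.
\end{equation}
Hence $e^{-\sigma_0t}\mathsf m_{\eps,b}$ converges weakly to $e^{-\sigma_0t}\mathsf m_b$.

Finally, apply \eqref{eq:thin} with $q=p_c-B\eps$ for $B$ large, and then \eqref{eq:sub}. This shows that every exponential function of $x$ is uniformly integrable under $\mathsf m_{\eps,b}$ on bounded time intervals. Since $\mathsf m_b$ has a density, the proposition follows after the change of units \eqref{eq:units}.
\end{proof}

\section{Proof of Proposition~\ref{prop:speed}}\label{sec:speed}

We grow the cluster through a two-dimensional array of boxes. In Section~\ref{sec:boxes}, we show that the first moment gains an exponentially large factor from one box to the next. In Section~\ref{sec:restart}, we state the lemma which restarts the growth from an explored set. Section~\ref{sec:conclusion} compares the construction with oriented percolation, and Section~\ref{sec:proofrestart} proves the lemma.

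\subsection{Boxes and first moments}\label{sec:boxes}

Fix $\uu$, a unit vector $\uu'\perp\uu$, and $\mathsf v\in(0,2)$. Choose $b,\delta\in(0,1)$ such that
\begin{equation}
\lambda_0:=b-\tfrac14(\mathsf v^2+\delta^2)>0.
\end{equation}
In this section, $\omega$ is a percolation configuration of parameter $p':=p_c+b\eps$. Its law is $\PP$, and $D$ refers to $\omega$ unless stated otherwise. The remaining $(1-b)\eps$ is kept for sprinkling.

Let $K$ be large, and let $T:=\lfloor K\ell\rfloor$. For $z=(i,j)\in\{0,1,\dots\}^2$, let $x_z$ be a point of $\Z^d$ closest to $K\xi\big((i+j)\mathsf v\uu+(i-j)\delta\uu'\big)$. Set
\begin{equation}
Q_z:=\Lambda_\xi(x_z),\qquad R_z:=\Lambda_{C_0K\xi}(x_z),
\end{equation}
where $C_0\ge5$ is a constant. The \emph{generation} of $z$ is $i+j$. A \emph{step} is a pair $(z,z')$ with $z'-z\in\{(1,0),(0,1)\}$. For a step, $Q_{z'}\subset R_z$.

\begin{Lem}\label{lem:gain}
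One can choose $C_0$ such that the following holds when $K$ is large and $\eps$ is small in terms of $K$. For every step $(z,z')$ and every $a\in Q_z$,
\begin{equation}
\sum_{y\in Q_{z'}}\PP[D_{R_z}(a,y)\le T]\ge e^{\lambda_0K/2}\chi.
\end{equation}
\end{Lem}
\begin{proof}
The set $Q_{z'}-a$ contains $\Z^d\cap\xi U$ for some cube $U$ of the grid $\frac12\Z^d$ at bounded distance from one of the points $K(\mathsf v\uu\pm\delta\uu')$. There are finitely many such cubes. By Proposition~\ref{prop:first} with $t_1=K-1$ and $t_2=K$,
\begin{equation}
\sum_{y\in Q_{z'}}\PP[D(a,y)\le T]\ge e^{\lambda_0K-O(\log K)}\chi.
\end{equation}
It remains to discard the paths that leave $\Lambda_r(a)\subset R_z$, where $r=(C_0K-1)\xi$. Thin the configuration down to $q=p_c-\eps$ as in \eqref{eq:thin}, and cut the path at its first exit from $\Lambda_r(a)$. By the BK inequality and \eqref{eq:phi}, the sum over $y$ of the probability that such a path of length at most $T$ joins $a$ to $y$ is at most
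\begin{equation}
(p'/q)^T\varphi_q(\Lambda_r)\,\chi\lesssim e^{CK-c(C_0K-1)}\chi.
\end{equation}
Here $c$ and $C$ depend only on $d$ and $L$. It suffices to take $C_0>2C/c$.
\end{proof}

Fix this $C_0$. Choose an integer $J$ such that each $R_z$ meets fewer than $J/2$ of the regions $R_{z''}$, and such that regions of the same generation are disjoint when their first indices differ by at least $J$. All the relevant lengths are proportional to $K\xi$, so $J$ can be chosen \emph{independently of $K$ and $\eps$}. Set
\begin{equation}
\eta:=(1-b)\eps/J.
\end{equation}

\subsection{Restarting from a set of large capacity}\label{sec:restart}

Let $g(x)\asymp\langle x\rangle^{2-d}$ be the Green function of simple random walk on the nearest-neighbour lattice. The \emph{energy} of $f:\Z^d\to[0,\infty)$ is
\begin{equation}
\mathcal E(f):=\sum_{x,y}f(x)f(y)\,g(x-y),
\end{equation}
and we write $\mathcal E(A):=\mathcal E(\one_A)$ for a finite set $A$. We use the following standard facts, see \cite{LL10}. The kernel $g$ is positive definite, so $\sqrt{\mathcal E}$ satisfies the triangle inequality. The Newtonian capacity $\Capa(A)$ is increasing in $A$ and satisfies
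\begin{equation}\label{eq:cap}
\Capa(A)\ge|A|^2/\mathcal E(A).
\end{equation}
The equilibrium measure $e_A$ is supported on $A$, has mass $\Capa(A)$, and satisfies $g*e_A\le1$ everywhere.

Let $(z,z')$ be a step and let $S\subset R_z$. An \emph{exit} is an oriented edge $e=(e^-,e^+)$ with $e^-\in S$ and $e^+\in R_z\setminus S$. Given weights $w(e)\in[0,1]$, we \emph{activate} each exit with probability $\eta w(e)$, independently of the other exits and of $\omega$. We then set
\begin{equation}\label{eq:Sprime}
S':=\{y: D_{R_z\setminus S}(e^+,y)\le T\text{ for some activated exit }e\}.
\end{equation}
This set depends on $\omega$ only through the edges inside $R_z\setminus S$.

\begin{Lem}\label{lem:restart}
Let $\delta_0>0$. There exist $K$, $\Gamma\ge4g(0)^2$ and $M$ such that the following holds for small $\eps$, with $N:=M\eps^{-2}$. Let $(z,z')$ be a step, and let $S\subset R_z$ satisfy
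\begin{equation}\label{eq:hyp}
\Capa(S\cap Q_z)\ge N,\qquad\mathcal E(S)\le4J^2\Gamma N.
\end{equation}
Then there are weights $w$ such that, with probability at least $1-3\delta_0$,
\begin{equation}\label{eq:success}
\Capa(S'\cap Q_{z'})\ge N,\qquad\mathcal E(S')\le\Gamma N.
\end{equation}
\end{Lem}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:speed}}]
Fix $\pi_0<1$ above the critical point of oriented site percolation on $\Z^2$. By \cite{LSS97}, there is $\delta_0=\delta_0(J)>0$ such that every $J$-dependent $\{0,1\}$-valued field on $\Z$ with marginals at least $1-6\delta_0$ dominates an i.i.d.\ field of density $\pi_0$. We apply Lemma~\ref{lem:restart} with this $\delta_0$.

For each step $(z,z')$ and each edge $e$ inside $R_z$, take an independent uniform variable $\zeta^{z,z'}_e\in[0,1]$. In this step, an exit $e$ will be activated when $\zeta^{z,z'}_e\le\eta w(e)$. Let $\omega^+$ consist of the $\omega$-open edges and the edges $e$ with $\zeta_e^{z,z'}\le\eta$ for some step. Its edges are independent, and each is open with probability at most $p'+J\eta=p_c+\eps$. Hence $\omega^+$ is dominated by $\PP_{p_c+\eps}$.

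We construct increasing finite sets $\mathcal D_n\subset\Z^d$ and sets $\mathcal G_n$ of indices of generation $n$, such that
\begin{equation}\label{eq:good}
\Capa(\mathcal D_n\cap Q_z)\ge N\qquad\text{for every }z\in\mathcal G_n.
\end{equation}

Let $\mathcal G_0=\{(0,0)\}$ and $\mathcal D_0=\Lambda_\xi\cap m\Z^d$. Since $1\ll N\ll\xi^d$, the integer $m$ can be chosen so that $|\mathcal D_0|=(2g(0)+o(1))N$. On $\mathcal D_0$, one has
\begin{equation}
g*\one_{\mathcal D_0}=g(0)+O(\xi^2m^{-d})=g(0)+O(N\xi^{2-d})=g(0)+o(1).
\end{equation}
Thus $\mathcal E(\mathcal D_0)\le\Gamma N$, and \eqref{eq:good} holds for $n=0$ by \eqref{eq:cap}.

Suppose that $\mathcal D_n$ and $\mathcal G_n$ are constructed. For each step $(z,z')$ with $z\in\mathcal G_n$, take $S=\mathcal D_n\cap R_z$ and the weights of Lemma~\ref{lem:restart}. Reveal which exits are activated. Then discover $S'$ one vertex at a time by breadth-first search, querying only edges that touch an already discovered vertex. Stop early if the energy of the discovered set exceeds $\Gamma N$. The step is \emph{successful} if \eqref{eq:success} holds, in which case all of $S'$ is discovered. These searches all start from the same $\mathcal D_n$ and ignore one another. Let $\mathcal D_{n+1}$ be the union of $\mathcal D_n$ and the discovered sets. Let $\mathcal G_{n+1}$ be the set of endpoints of successful steps. Then \eqref{eq:good} holds at generation $n+1$.

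We check that Lemma~\ref{lem:restart} applies at every stage. Each discovered set has energy at most $(\sqrt{\Gamma N}+\sqrt{g(0)})^2\le4\Gamma N$. The set $\mathcal D_n\cap R_z$ is covered by at most $J$ sets among $\mathcal D_0$ and the discovered sets. With \eqref{eq:good}, this gives \eqref{eq:hyp}. Moreover, every edge of $\omega$ queried before generation $n$ touches $\mathcal D_n$. Given the past, the other edges and the variables $\zeta$ of generation $n$ have their original law.

Given the past, both steps from a given $z\in\mathcal G_n$ succeed with probability at least $1-6\delta_0$. These events depend on the regions $R_z$ only, so they are $J$-dependent. By the choice of $\delta_0$, the process $(\mathcal G_n)$ dominates oriented site percolation of parameter $\pi_0$. With positive probability, $\mathcal G_n$ is therefore non-empty for all $n$.

Every point of $\mathcal D_{n+1}$ is within $\omega^+$-distance $T+1$ of $\mathcal D_n$. So with positive probability, for every $n$, some $y$ with $\uu\cdot y\ge n\mathsf vK\xi-O(\xi)$ is within $\omega^+$-distance $n(T+1)$ of $\mathcal D_0$. This event is increasing, so it also has positive probability under $\PP_{p_c+\eps}$. By the FKG inequality, we may further require that all edges inside $\Lambda_\xi$ are open. Then
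\begin{equation}
\liminf_{n\to\infty}\frac{H_n(\uu)}n\ge\frac{\mathsf vK\xi}{T+1}=(1-o(1))\,\mathsf v\,\frac\xi\ell.
\end{equation}
Since $\mathsf v<2$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:restart}}\label{sec:proofrestart}

We choose $K$, then $\Gamma$, then $M$, and finally $\eps$. The constants $C_K$ may depend on $K$ and on the parameters fixed before it, but not on $\Gamma$ or $M$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\eps\downarrow0$. They may depend on all the other parameters, but are uniform in $z,z'$ and $S$. We set
\begin{equation}
\rho:=\eps^{-9/20},\qquad\kappa(x):=\PP[D(0,x)\le T].
\end{equation}

\paragraph{Bounds on $\kappa$.} By \eqref{eq:thin} with $q=p_c-\eps$,
\begin{equation}\label{eq:k1}
\kappa\le C_K\tau,\qquad\|\kappa\|_1\le C_K\eps^{-1}.
\end{equation}
At short distances, we need a constant that does not depend on $K$. Couple $\omega$ monotonically with a critical configuration. If $D(0,x)\le T$, then either $0$ and $x$ are connected at $p_c$, or a geodesic uses an edge that is closed at $p_c$. Cutting at this edge and using the BK inequality gives
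\begin{equation}\label{eq:k2}
\kappa(x)\le\tau(x)+\eps\sum_{u\sim u'}\kappa(u)\kappa(x-u')\le\big(1+C_K\eps\langle x\rangle^2\big)\tau(x).
\end{equation}

Let $A:=S\cap Q_z$ and $\nu:=Ne_A/\Capa(A)$. This measure has mass $N$, with $g*\nu\le1$ and $\mathcal E(\nu)\le N$. We claim that, for small $\eps$,
\begin{equation}\label{eq:k3}
\kappa*\nu\le C_1\ \text{ on }\Z^d,\qquad\kappa*\kappa*g(0)\le C_2,
\end{equation}
where $C_1$ and $C_2$ depend only on $d$ and $L$. For the first bound, use \eqref{eq:k2} at distances at most $\rho$ and \eqref{eq:k1} beyond. This suffices because $\eps\rho^2=o(1)$ and $N\rho^{2-d}=o(1)$. The second bound follows from \eqref{eq:k1} and \eqref{eq:k2} by dominated convergence, since $\tau*\tau*g(0)<\infty$.

\paragraph{The weights.} Set
\begin{equation}
w(e):=\frac{\kappa*\nu(e^-)}{C_1}\in[0,1],\qquad\bar w(u):=\sum_{e:\,e^+=u}w(e).
\end{equation}
By \eqref{eq:k1}, the Cauchy--Schwarz inequality for $\mathcal E$, and \eqref{eq:hyp},
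\begin{equation}\label{eq:w1}
\|\bar w\|_1\le C_K\sum_{u\in S}g*\nu(u)\le C_K\sqrt{\mathcal E(S)\,\mathcal E(\nu)}\le C_K\sqrt\Gamma\,N.
\end{equation}
Also $\bar w(u)\le\sum_{u'\sim u}\one_S(u')$, so $\mathcal E(\bar w)\lesssim\mathcal E(S)=O(\eps^{-2})$. Splitting at distance $\rho$ and using $d\ge7$, we get for $j\in\{2,4\}$,
\begin{equation}\label{eq:w2}
\sum_{u,u'}\bar w(u)\bar w(u')\langle u-u'\rangle^{2+j-d}\lesssim\rho^j\mathcal E(\bar w)+\rho^{2+j-d}\|\bar w\|_1^2=o(\eps^{-2-j/2}).
\end{equation}

\paragraph{The first moment.} Let $Y:=S'\cap Q_{z'}$ and
\begin{equation}
\Psi_y:=\sum_ew(e)\one\{D_{R_z\setminus S}(e^+,y)\le T\}.
\end{equation}
For $a\in A$ and $y\in Q_{z'}\setminus S$, cut a path from $a$ to $y$ at its last visit to $S$. The BK inequality gives
\begin{equation}
\PP[D_{R_z}(a,y)\le T]\le\sum_e\kappa(e^--a)\,\PP[D_{R_z\setminus S}(e^+,y)\le T].
\end{equation}
Multiply by $\nu(a)$ and sum over $a$ and $y$. By \eqref{eq:k3}, the omitted points $y\in S$ account for at most $C_1|S|\le C_1\mathcal E(S)/g(0)=O(\eps^{-2})$. Lemma~\ref{lem:gain} therefore yields
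\begin{equation}\label{eq:psi1}
C_1\sum_{y\in Q_{z'}}\EE[\Psi_y]\ge Ne^{\lambda_0K/2}\chi-O(\eps^{-2}).
\end{equation}
This is the reversed BK bound that we need: avoiding $S$ costs only the factor $C_1$.

If $D(u,y)\le T$ and $D(u',y)\le T$, then some vertex is joined to $u$, $u'$ and $y$ by edge-disjoint open paths of length at most $T$. By the BK inequality, \eqref{eq:k1}, and \eqref{eq:w2} with $j=2$,
\begin{equation}\label{eq:psi2}
\sum_y\EE[\Psi_y^2]\le\|\kappa\|_1\sum_{u,u'}\bar w(u)\bar w(u')\,\kappa*\kappa(u-u')=o(\eps^{-4}).
\end{equation}
Given $\omega$, the point $y$ lies in $S'$ with probability at least $1-e^{-\eta\Psi_y}\ge\eta\Psi_y-\eta^2\Psi_y^2$. As $\eta\chi\asymp(1-b)/J$, \eqref{eq:psi1} and \eqref{eq:psi2} give $\EE|Y|\ge c\,e^{\lambda_0K/2}N$, with $c>0$ independent of $K$, $\Gamma$ and $M$. We now fix $K$ so large that
\begin{equation}\label{eq:mean}
\EE|Y|\ge\max(1,8C_2/\delta_0)\,N.
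\end{equation}

\paragraph{Second moments.} Let $f(x):=\PP[x\in S']$. A union bound gives $f\le\eta\,\bar w*\kappa$. By \eqref{eq:k1}, \eqref{eq:w1}, and \eqref{eq:w2} with $j=4$,
\begin{equation}\label{eq:f}
\|f\|_1\le C_K\sqrt\Gamma\,N,\qquad\mathcal E(f)\le\eta^2\sum_{u,u'}\bar w(u)\bar w(u')\,\kappa*\kappa*g(u-u')=o(\eps^{-2}).
\end{equation}
Suppose that $x,y\in S'$, and choose for each of them an activated exit and a path as in \eqref{eq:Sprime}. If the two paths are vertex-disjoint, the two events occur disjointly. Otherwise, cut both paths at the last vertex $u$ of the second that lies on the first. The BK inequality, applied to $\omega$ and the activations together, gives
\begin{equation}\label{eq:pair}
\PP[x,y\in S']\le f(x)f(y)+\sum_uf(u)\,\kappa(x-u)\,\kappa(y-u).
\end{equation}
We draw three consequences from \eqref{eq:pair}.

First, $\EE[\mathcal E(S')]\le\mathcal E(f)+C_2\|f\|_1\le C_K\sqrt\Gamma\,N$. We fix $\Gamma\ge4g(0)^2$ so large that, by Markov's inequality,
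\begin{equation}\label{eq:bad1}
\PP[\mathcal E(S')>\Gamma N]\le C_K/\sqrt\Gamma\le\delta_0.
\end{equation}

Second, $\mathrm{Var}|Y|\le\|f\|_1\|\kappa\|_1^2\le C_K\sqrt\Gamma\,N^2/M$. We fix $M$ so large that, by \eqref{eq:mean} and Chebyshev's inequality,
\begin{equation}\label{eq:bad2}
\PP\big[|Y|<\tfrac12\EE|Y|\big]\le\delta_0.
\end{equation}

Third,
\begin{equation}
\EE[\mathcal E(Y)]\le\mathcal E(f)+\sum_uf(u)\sum_{x\in Q_{z'}}\kappa(x-u)\,\kappa*g(x-u).
\end{equation}
The inner sum is always at most $C_2$. If $u$ is at distance more than $\rho$ from $Q_{z'}$, it is at most $C_K\sum_{|x|>\rho}\langle x\rangle^{6-2d}=o(1)$, so these points contribute $o(\eps^{-2})$. Let $\Sigma$ be the set of points outside $Q_{z'}$ at distance at most $\rho$ from it. It is covered by $O(\rho)$ pieces of coordinate hyperplanes of diameter $O(\xi)$. The sum of any translate of $\tau$ over one such piece is $O(\xi)$. Hence
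\begin{equation}
\sum_{u\in\Sigma}f(u)=O\big(\eta\|\bar w\|_1\rho\,\xi\big)=O(\eps^{-39/20}).
\end{equation}
The remaining points lie in $Q_{z'}$, where $f$ sums to $\EE|Y|$. Thus $\EE[\mathcal E(Y)]\le C_2\EE|Y|+o(\eps^{-2})\le2C_2\EE|Y|$, and
\begin{equation}\label{eq:bad3}
\PP\big[\mathcal E(Y)>2C_2\EE|Y|/\delta_0\big]\le\delta_0.
\end{equation}

Outside the events in \eqref{eq:bad2} and \eqref{eq:bad3}, the bounds \eqref{eq:cap} and \eqref{eq:mean} give
\begin{equation}
\Capa(Y)\ge\frac{|Y|^2}{\mathcal E(Y)}\ge\frac{\delta_0\,\EE|Y|}{8C_2}\ge N.
\end{equation}
With \eqref{eq:bad1}, this shows that \eqref{eq:success} holds with probability at least $1-3\delta_0$. \qed

\end{document}
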